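\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mdframed}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}

\newcommand{\BSS}{\mathrm{BSS}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\KL}{\mathrm{D}}
\newcommand{\sle}{\le_{\mathrm{sos}}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Best Separable State Below the Square-Root Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

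\begin{document}
\maketitle

\begin{abstract}
Given a measurement $0\preceq M\preceq I$ on $\C^n\otimes\C^n$, the \emph{best separable state} problem asks for $\BSS(M)$, the largest probability with which $M$ accepts a product state. The fastest known algorithms that tell two constant values of $\BSS(M)$ apart take time $\exp(\widetilde O(\sqrt n))$. For distinguishing the value $1$ from the value $q/n$, Anderson, Hopkins, and Rajaraman achieve time $n^{O(\sqrt q)}$.

We show that the square root is not a barrier when the soundness is small. For all constants $c,\delta\in(0,1]$ there is a constant $s=2^{-O(1/(c\delta))}$ such that $\BSS(M)\ge c$ can be distinguished from $\BSS(M)\le s$ in time $\exp(n^\delta)$. For $q=o(n)$, we distinguish $1$ from $q/n$ in time $\exp((\log n)^{O(1)}q^{o(1)})$. In particular, under the Exponential Time Hypothesis, BSS with constant completeness and soundness $o(1)$ is not NP-hard. Our algorithms also find a good product state.

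The analysis combines a telescoping sum of quantum mutual informations with a parallel repetition theorem for independent pseudo-distributions. The latter rests on a new pinning lemma whose cost is logarithmic in the dimension.
\end{abstract}

\tableofcontents

\section{Introduction}

How long does it take to certify that a quantum measurement almost never accepts an unentangled state? For a Hermitian matrix $0\preceq M\preceq I$ on $\C^n\otimes\C^n$, write
\[
f(x,y)=\ip{x\otimes y,\,M(x\otimes y)},\qquad \BSS(M)=\max_{\norm x=\norm y=1}f(x,y).
\]
In the \emph{$c$ versus $s$} version of the best separable state problem (BSS), we must distinguish $\BSS(M)\ge c$ from $\BSS(M)\le s$. We call $c$ the completeness and $s$ the soundness. This is the optimization problem faced by two unentangled provers, so algorithms for it give upper bounds on $\mathrm{QMA}[2]$. When $M$ projects onto a subspace of $n\times n$ matrices, it asks how close that subspace comes to a matrix of rank one.

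For constant $c$ and $s$, the known lower bound under the Exponential Time Hypothesis (ETH) is only quasipolynomial \cite{HM13}. Barak, Kothari, and Steurer \cite{BKS17} gave the first subexponential algorithm, with running time $\exp(\widetilde O(\sqrt n))$ for $c=1$, using the sum-of-squares (SoS) hierarchy. Three recent papers sharpen and extend their result.

\begin{theorem}[\cite{AHR26,JWX26a,JWX26b}]\label{thm:prior}
The following problems can be solved within the stated times.
\begin{enumerate}
\item $1$ versus $1-\epsilon$, in time $n^{O(\sqrt{n/\epsilon})}$ \cite{AHR26,JWX26a}.
\item $1$ versus $q/n$ for $1\le q\le n/2$, in time $n^{O(\sqrt q)}$ \cite{AHR26}.
\item $c$ versus $c-\epsilon$ for any $c$, in time $\exp(\widetilde O(\sqrt n/\epsilon))$ \cite{JWX26b}.
\end{enumerate}
\end{theorem}

For constant soundness, however small, each of these bounds has $\sqrt n$ in the exponent. Anderson, Hopkins, and Rajaraman \cite{AHR26} ask whether it can be reduced. We show that it can be replaced by $n^{O(1/\log(1/s))}$. All logarithms are to base $2$.

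\begin{theorem}[Main result, see Theorems~\ref{thm:cs} and~\ref{thm:qn}]\label{thm:main}
There is a deterministic algorithm for BSS with the following guarantees.
\begin{enumerate}
\item Let $c,s\in(0,1]$ be such that $L=\log\frac1{4s^c}\ge1$. The algorithm solves $c$ versus $s$ in time
\[
\exp\!\big(O(s^{-2}\,n^{8/L}\log^2 n)\big).
\]
\item Let $1\le q\le n/16$. The algorithm solves $1-\frac1{\log n}$ versus $\frac qn$ in time
\[
\exp\!\Big((\log n)^6\cdot2^{O(\sqrt{\log 2q})}\cdot q^{O(1/\log(n/q))}\Big).
\]
\end{enumerate}
On YES instances it also finds unit vectors $u,v$ with $f(u,v)>s$, respectively $f(u,v)>q/n$.
\end{theorem}

The first part improves on Theorem~\ref{thm:prior} for all constants with $s^c<2^{-18}$. The bound behind the second part improves on $n^{O(\sqrt q)}$ for every $q$ between a fixed power of $\log n$ and $2^{-20}n$. For example, $1$ versus $n^{-0.01}$ previously took time $\exp(\widetilde O(n^{0.495}))$ and now takes time $\exp(2^{O(\sqrt{\log n})})$. We have not optimized the constants.

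\begin{corollary}\label{cor:main}
Fix $c\in(0,1]$.
\begin{enumerate}
\item For each $\delta\in(0,1]$ there is $s=2^{-O(1/(c\delta))}$ such that $c$ versus $s$ can be solved in time $\exp(O(n^\delta))$.
\item If $s(n)\to0$, then $c$ versus $s(n)$ can be solved in time $\exp(n^{o(1)})$. Under ETH it is therefore not NP-hard under polynomial-time reductions.
\end{enumerate}
\end{corollary}

For the first item, take $L=9/\delta$. For the second, run the algorithm with soundness $\max\{s(n),2^{-\sqrt{\log n}}\}$.

The theorem has two further readings. Given a subspace that contains a rank-one matrix, we find in time $\exp(O(n^\delta))$ a nonzero matrix $X$ in the subspace with $\norm X_F^2\le2^{O(1/\delta)}\norm X_{\mathrm{op}}^2$: take $X$ to be the projection of $u\otimes v$. Also, consider a $\mathrm{QMA}[2]$ protocol with $m$-qubit proofs, a $\mathrm{poly}(m)$-size verifier, constant completeness, and soundness $2^{-t}$, where $t$ is at least a large constant. It can be simulated in time $\exp(2^{O(m/t+\sqrt m)})$. Amplification by repetition makes the proofs longer in proportion to $t$, so this does not give a new upper bound on $\mathrm{QMA}[2]$ itself.

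The proofs are written over $\C$ and apply verbatim over $\R$. Running times treat semidefinite programs and eigendecompositions as exact, and omit a factor polynomial in the bit length of $M$. The decision algorithms use only the value of one semidefinite program, and a negligible decrease in $c$ absorbs the error in computing it.

\paragraph{Open problems}
The statement one would most like to have is a quasipolynomial-time algorithm for every constant gap. We fall short of it in two ways. First, we do not improve Theorem~\ref{thm:prior} for gaps such as $1$ versus $1/2$. Section~\ref{sec:limit} shows that our type of rounding cannot do so, and that the exponent $O(1/\log(1/s))$ is optimal for it. Can $1$ versus $1/2$ be solved in time $\exp(n^{0.49})$? Second, even for $s=n^{-0.01}$ our exponent is $2^{O(\sqrt{\log n})}$. Can it be made polylogarithmic?

\paragraph{AI usage statement}
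This paper was written by an AI system. The proofs have not been checked by a human referee or by a proof assistant.

\subsection{Related work}

\paragraph{Sum of Squares for Best Separable State}
The closest earlier work is \cite{BKS17,AHR26,JWX26a,JWX26b}. These papers produce a matrix that is nearly of rank one in Frobenius norm, or has a dominant singular value. The square root appears when the remaining $n-1$ singular values are summed. We use the standard relaxation, but we only aim to make $x$ and $y$ independent, and they may both keep high rank. For arbitrary quartic forms on the sphere, Bhattiprolu, Ghosh, Guruswami, Lee, and Tulsiani \cite{BGGLT17} obtain approximation ratio $O(n/q)$ at degree $q$.

\paragraph{Global Correlation Rounding}
Conditioning until an entropy stops decreasing is the method of Barak, Raghavendra, and Steurer \cite{BRS11} and of Raghavendra and Tan \cite{RT12}. Brand\~ao and Harrow \cite{BH13}, following Brand\~ao, Christandl, and Yard \cite{BCY11}, run it with quantum measurements and von Neumann entropy. The chain-rule step in our pinning lemma is theirs. What we add is the choice of measurement and an error bound that is relative rather than additive. Reweighing by a sum of squares comes from \cite{BKS14,BKS17}. Testing a vector of observables through random signs, with a fourth-moment estimate, is familiar from proofs of the noncommutative Grothendieck inequality; see \cite{RV15}.

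\paragraph{Parallel Repetition}
The identity $\BSS(M^{\otimes R})=\BSS(M)^R$ holds when $M$ is a sum of tensor products of positive semidefinite matrices \cite{HM13}, but fails in general \cite{HW08}. Weaker forms are known for random subspaces \cite{Mon13}, and for general $M$ with a rate that depends on the dimension \cite{LW17}. Our repetition theorem holds for every $M$, but only against states that come from pseudo-distributions of high degree. Its proof bounds a $2r$-th moment by the square of an $r$-th moment, as in the argument of Aida and Stroock \cite{AS94} that derives concentration from a Poincar\'e inequality.

\paragraph{QMA[2] and Special Cases of BSS}
Quasipolynomial-time algorithms are known for one-way LOCC measurements \cite{BCY11} and for nonnegative matrices \cite{BKS14}. Polynomial time suffices when $M$ has bounded Frobenius norm; see \cite{Mal26,JWX26b,BM26} for recent results. On the side of lower bounds, there is now a quantum oracle separating $\mathrm{QMA}[2]$ from $\mathrm{QMA}$ \cite{BGH26}, and there are size bounds for semidefinite descriptions of the separable states \cite{GHR26}. The shape of Corollary~\ref{cor:main} resembles the subexponential algorithm for Unique Games of Arora, Barak, and Steurer \cite{ABS15}.

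\section{Technical Overview and Warmup}\label{sec:overview}

We first prove a special case which shows where the exponent $1/\log(1/s)$ comes from.

\paragraph{The convex relaxation}
We maximize $\pE f(x,y)$ over degree-$D$ pseudo-expectations $\pE$ on pairs of unit vectors. This takes time $n^{O(D)}$. We view the moments of $\pE$ as quantum states:
\begin{equation}\label{eq:omega}
\omega_r=\pE\,(xx^*\otimes yy^*)^{\otimes r},\qquad S_r=S(\omega_r),\qquad \Delta_R=2S_{R/2}-S_R,
\end{equation}
where $S$ is the von Neumann entropy and $R$ is even. The state $\omega_r$ lives on registers $A_1,B_1,\dots,A_r,B_r$, and $\Delta_R$ is the mutual information between the two halves of $\omega_R$.

\subsection{Multiplicative measurements}

\begin{theorem}[Warmup result]\label{thm:warmup}
Suppose that $\BSS(M^{\otimes R})=\BSS(M)^R$ for all $R$. If the relaxation of degree $4\cdot2^J$ has value $1$, where $J\ge1$, then $\BSS(M)\ge n^{-2/J}$.
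\end{theorem}

\begin{proof}
The entropy per copy lies between $0$ and $2\log n$, and
\begin{equation}\label{eq:telescope}
\frac{\Delta_R}{R}=\frac{S_{R/2}}{R/2}-\frac{S_R}{R}.
\end{equation}
Summing over $R=2,4,\dots,2^J$, we find an $R=2r$ with $\Delta_R\le(2R\log n)/J$.

Now apply the measurement $M$ to $R$ disjoint pairs of registers, each consisting of an $A$ register from one half and a $B$ register from the other. On $\omega_R$ all of these tests accept. The relative entropy of $\omega_R$ with respect to $\omega_r\otimes\omega_r$ is $\Delta_R$, so on $\omega_r\otimes\omega_r$ they all accept with probability at least $2^{-\Delta_R}$. Writing $\pE'$ for an independent copy of $\pE$, and $\pE_x,\pE_y$ for the marginals of $\pE$, we get
\[
n^{-2R/J}\le\pE\pE'\,f(x,y')^rf(x',y)^r\le\pE_x\pE_y\,f(x,y)^R .
\]
The right side is the probability that $M^{\otimes R}$ accepts the product state $\pE_x(xx^*)^{\otimes R}\otimes\pE_y(yy^*)^{\otimes R}$. It is therefore at most $\BSS(M^{\otimes R})=\BSS(M)^R$.
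\end{proof}

\subsection{Removing the multiplicativity assumption}

For actual distributions, $\E_x\E_yf^R\le\BSS(M)^R$ is trivial. We prove a substitute for pseudo-distributions whose degree is polynomially larger than $R$ (Theorem~\ref{thm:repetition}):
\[
\pE_x\pE_y\,f^R\le\big(2(\BSS(M)+\eta)\big)^R\qquad\text{at degree }O(R^4\eta^{-2}\log n).
\]
The proof halves the exponent repeatedly. Given $\pE_x\pE_yf^{2r}=\mu$, we reweigh the two sides separately to get $\pE_x\pE_yf^r\ge\sqrt{\mu/2}$. At $r=1$ we are done, since $\pE_x\pE_yf$ is the acceptance probability of a product of two density matrices on $\C^n$.

To halve the exponent, regard $p(x)=f(x,\cdot)^r$ as a vector in the Hilbert space $L^2(\pE_y)$. We know that $\pE_x\norm{p(x)}^2=\mu$, and it is enough to arrange that $\norm{\pE_xp(x)}^2\ge\mu/2$. Since $\mu$ can be exponentially small in $r$, an additive error bound is of no use here.

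\paragraph{A new pinning lemma}
In general, pinning a vector close to its mean costs a number of steps comparable to its dimension. Our vector has an additional property. Each of its coordinates can be estimated by a quantum measurement on $k\approx r^2/\eta$ copies of $x$, and the estimates have total second moment $O(\norm{p(x)}^2)$. We measure a random signed sum of the coordinates and condition on the outcome. While $p(x)$ is far from its mean, two such outcomes have constant correlation. Each measurement then reveals a constant amount of information about a further block of $k$ copies. That block has entropy at most $k\log n$, so $O(k\log n)$ measurements suffice, whatever the dimension of $p$ and the size of $\mu$.

\section{Preliminaries}\label{sec:prelims}

We assume $n\ge2$. Polynomials have real coefficients, and their variables are the real and imaginary parts of the coordinates of $x$ and $y$. If $X$ is Hermitian, then $\ip{x^{\otimes k},Xx^{\otimes k}}$ is a polynomial of degree $2k$. It is a sum of squares if $X\succeq0$.

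\paragraph{Pseudo-Distributions.}
We write $p\equiv p'$ if $p-p'$ lies in the ideal generated by $\norm x^2-1$ and $\norm y^2-1$. We write $p\sle p'$ if $p'-p\equiv\sigma$ for a sum of squares $\sigma$. The \emph{degree of the certificate} is the largest degree of a term in the corresponding identity.

\begin{definition}[Pseudo-expectation]
A \emph{degree-$D$ pseudo-expectation} is a linear functional $\pE$ on polynomials of degree at most $D$ such that $\pE1=1$, and $\pE p\ge0$ whenever $0\sle p$ has a certificate of degree at most $D$. Pseudo-expectations in $x$ alone, or in more vectors, are defined in the same way.
\end{definition}

One can optimize a linear objective over degree-$D$ pseudo-expectations in time $n^{O(D)}$; see \cite{BS16} for background. Pseudo-expectations satisfy $(\pE pp')^2\le\pE p^2\,\pE p'^2$ when $p,p'$ have degree at most $D/2$. Inequalities of the form $0\sle p\sle p'$ can be multiplied together, and the degrees of their certificates add. Lagrange's identity gives $|\ip{a,b}|^2\sle\norm a^2\norm b^2$ for vectors $a,b$ of polynomials.

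\begin{fact}[Independent products]\label{fact:product}
Let $\pE_1,\pE_2$ be degree-$D$ pseudo-expectations in disjoint sets of variables. If $P$ is a sum of squares of degree at most $D$ in both sets, then $\pE_2P$ is a sum of squares in the first set. Consequently $\pE_2$ preserves inequalities $\sle$ with certificates of degree at most $D$, and $\pE_1\pE_2$ is a degree-$D$ pseudo-expectation.
\end{fact}

\begin{proof}
Write $h=\sum_\alpha h_\alpha y^\alpha$, where the $y^\alpha$ are monomials in the second set. Then $\pE_2h^2=\sum_{\alpha,\beta}h_\alpha h_\beta\,\pE_2[y^\alpha y^\beta]$, and the matrix $(\pE_2[y^\alpha y^\beta])$ is positive semidefinite.
\end{proof}

\paragraph{Reweighing.}
If $w$ is a sum of squares and $\pE w>0$, the \emph{reweighing} of $\pE$ by $w$ is the functional $p\mapsto\pE[wp]/\pE[w]$. It is a pseudo-expectation of degree $D-\deg w$. If instead $\pE w=0$, then Cauchy--Schwarz gives $\pE[wp]=0$ whenever $\deg w+2\deg p\le D$. We will therefore ignore outcomes of probability zero.

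\paragraph{Entropy.}
For $D\ge4r$, the matrix $\omega_r$ of \eqref{eq:omega} is a density matrix, and tracing out a register deletes the corresponding factor $xx^*$ or $yy^*$. We write $\KL(\cdot\|\cdot)$ for relative entropy and $S(A|B)=S(AB)-S(B)$. The following facts are standard \cite{Wil17}.

\begin{fact}\label{fact:quantum}
A state in dimension $d$ has entropy between $0$ and $\log d$. Moreover:
\begin{enumerate}
\item $\KL(\omega_{AB}\|\omega_A\otimes\omega_B)=S(A)+S(B)-S(AB)$.
\item Applying the same measurement to two states does not increase their relative entropy.
\item (Strong subadditivity) $S(A|BC)\le S(A|B)$.
\item (Holevo's bound) If $\lambda$ is random and $\lambda'$ is the outcome of a fixed measurement on a state $\rho_\lambda$, then $I(\lambda:\lambda')\le S(\E\rho_\lambda)-\E S(\rho_\lambda)$.
\end{enumerate}
\end{fact}

\begin{lemma}\label{lem:classical}
Let $P,Q$ be distributions on a finite set, let $Z$ be a real function on it, and let $0<\eta<1$. Then
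\begin{align}
\log\E_Q\,\eta^Z&\ge-\KL(P\|Q)-\log(1/\eta)\,\E_PZ,\label{eq:dv}\\
|\E_PZ-\E_QZ|&\le\Big(\sqrt{\E_PZ^2}+\sqrt{\E_QZ^2}\Big)\sqrt{\KL(P\|Q)}.\label{eq:hellinger}
\end{align}
\end{lemma}

\begin{proof}
For \eqref{eq:dv}, apply Jensen's inequality to $\log\E_P[\eta^ZQ/P]$. For \eqref{eq:hellinger}, write $P-Q=(\sqrt P+\sqrt Q)(\sqrt P-\sqrt Q)$ and apply Cauchy--Schwarz. Then use
\[
\textstyle\sum(\sqrt P-\sqrt Q)^2=2-2\sum\sqrt{PQ}\le-2\ln\sum\sqrt{PQ}\le\KL(P\|Q).\qedhere
\]
\end{proof}

\section{\texorpdfstring{Best Separable State: $c$ vs $s$}{Best Separable State: c vs s}}\label{sec:cs}

This section proves the first part of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:cs}
Let $c,s\in(0,1]$ satisfy $L=\log\frac1{4s^c}\ge1$. There is $D=O(s^{-2}n^{8/L}\log n)$ such that, from any degree-$D$ pseudo-expectation with $\pE f\ge c$, one can find unit vectors $u,v$ with $f(u,v)>s$ in time $n^{O(D)}$.
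\end{theorem}

The decision algorithm answers YES if and only if the degree-$D$ relaxation has value at least $c$. The value is at least $\BSS(M)$, so this is correct on YES instances. Theorem~\ref{thm:cs} shows that it is correct on NO instances.

The rounding uses a parameter $0<\eta<1$ and the measurement
\[
M_\eta=M+\eta(I-M),\qquad f_\eta(x,y)=\ip{x\otimes y,\,M_\eta(x\otimes y)}.
\]
Since $\eta I\preceq M_\eta\preceq I$, the polynomial $f_\eta$ is a sum of squares and $\eta\sle f_\eta\sle1$.

\begin{mdframed}
\begin{algorithm}[Best Separable State Rounding]\label{alg:round}\mbox{}
\begin{description}
\item[Input:] $M$, a parameter $\eta$, a power of two $R_{\max}$, and a pseudo-expectation $\pE$.
\item[Operations:] For each $R\in\{2,4,\dots,R_{\max}\}$:
\begin{enumerate}
\item Set $\pE_x$ and $\pE_y$ to the two marginals of $\pE$.
\item For $r=R/2,R/4,\dots,1$, reweigh $\pE_x$ and $\pE_y$ as in Lemma~\ref{lem:halving}.
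\item Compute orthonormal eigenbases of $\pE_x\,xx^*$ and $\pE_y\,yy^*$. Evaluate $f(u,v)$ for every $u$ in the first basis and $v$ in the second.
\end{enumerate}
\item[Output:] The best pair $(u,v)$ found.
\end{description}
\end{algorithm}
\end{mdframed}

\subsection{The rounding success condition}

The algorithm will succeed at any scale $R$ where the mutual information $\Delta_R$ is small. We first show that at such a scale, the independent marginals already have a large $R$-th moment.

\begin{lemma}[Decoupling]\label{lem:decouple}
Let $R$ be even, and let $\pE$ have degree at least $4R$ and satisfy $\pE f\ge c$. If $\Delta_R\le R\log\frac1{4\eta^c}$, then the marginals of $\pE$ satisfy
\[
\pE_x\pE_y\,f_\eta^R\ge(4\eta)^R .
\]
\end{lemma}

\begin{proof}
Let $r=R/2$. Name the registers of the two halves $A_i,B_i$ and $A_i',B_i'$ for $1\le i\le r$. Apply the measurement $\{M,I-M\}$ to each of the $R$ disjoint pairs $A_iB_i'$ and $A_i'B_i$, and let $Z$ count the rejections. Let $P$ and $Q$ be the distributions of $Z$ on $\omega_R$ and on $\omega_r\otimes\omega_r$. Fact~\ref{fact:quantum} gives $\KL(P\|Q)\le\Delta_R$.

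In $\omega_R$, each measured pair is in the state $\omega_1$. Hence $\E_PZ\le(1-c)R$, and \eqref{eq:dv} gives
\[
\E_Q\,\eta^Z\ge2^{-\Delta_R}\,\eta^{(1-c)R}\ge(4\eta^c)^R\eta^{(1-c)R}=(4\eta)^R .
\]
The observable $\eta^Z$ is the tensor product of $M_\eta$ over the $R$ pairs. With $\pE'$ a copy of $\pE$ in new variables $(x',y')$, Fact~\ref{fact:product} gives
\[
\E_Q\,\eta^Z=\pE\pE'\big[f_\eta(x,y')^rf_\eta(x',y)^r\big]\le\tfrac12\,\pE\pE'\big[f_\eta(x,y')^{R}+f_\eta(x',y)^{R}\big]=\pE_x\pE_y\,f_\eta^R.\qedhere
\]
\end{proof}

\subsection{A new pinning lemma}

The next lemma concerns a single vector $x$ and does not involve $M$. In its statement, $N$ is the squared norm of the vector $(p_i(x))_i$. The polynomial $\widehat N$ is the total second moment of the quantum measurements that estimate the $p_i$.

\begin{lemma}[Pinning]\label{lem:pinning}
Let $X_1,\dots,X_T$ be Hermitian matrices on $(\C^n)^{\otimes k}$, and put
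\[
p_i=\ip{x^{\otimes k},X_ix^{\otimes k}},\qquad N=\sum_ip_i^2,\qquad \widehat N=\sum_i\norm{X_ix^{\otimes k}}^2 .
\]
Suppose that $N\sle1$ and $\widehat N\sle3N$, with certificates of degree at most $4k$. Let $0<\mu\le1$ and
\[
D_0=2000\,k\,\big(k\log n+\log(1/\mu)\big).
\]
If $\pE$ has degree $D\ge2D_0$ and $\pE N\ge\mu$, then it has a reweighing $\pE'$, by a sum of squares of degree at most $D_0$, such that
\[
\sum_i(\pE'p_i)^2\ge\mu/2 .
\]
If $T\le n^{O(k)}$, the reweighing can be found in time $n^{O(D)}$.
\end{lemma}

\begin{proof}
\emph{First phase.} As long as $\pE N^2>2(\pE N)^2$, reweigh by $N$. Each such step more than doubles $\pE N$, which never exceeds $1$. So there are at most $\log(1/\mu)$ steps, each costing degree $4k$. Rename the result $\pE$. It satisfies
\begin{equation}\label{eq:regular}
\nu:=\pE N\ge\mu,\qquad \pE N^2\le2\nu^2 .
\end{equation}

\emph{The measurements.} Let $\mathcal G$ be a $4$-wise independent sample space of sign vectors in $\{\pm1\}^T$, of size $\mathrm{poly}(T)$ \cite{ABI86}. For $g\in\mathcal G$, let $X_g=\sum_ig_iX_i$ have spectral decomposition $\sum_\lambda\lambda\Pi_{g,\lambda}$. The polynomials $\pi_{g,\lambda}=\norm{\Pi_{g,\lambda}x^{\otimes k}}^2$ are sums of squares, and
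\[
\sum_\lambda\pi_{g,\lambda}\equiv1,\qquad \sum_\lambda\lambda\,\pi_{g,\lambda}=\sum_ig_ip_i,\qquad \sum_\lambda\lambda^2\pi_{g,\lambda}=\norm{X_gx^{\otimes k}}^2 .
\]
Put $\xi_i=X_ix^{\otimes k}$. By $4$-wise independence and Lagrange's identity,
\begin{equation}\label{eq:fourth}
\E_g\norm{X_gx^{\otimes k}}^4=\widehat N^2+2\sum_{i\ne i'}\big(\mathrm{Re}\ip{\xi_i,\xi_{i'}}\big)^2\sle3\widehat N^2\sle27N^2 .
\end{equation}

\emph{Second phase.} For a transcript $z=(g_1,\lambda_1,\dots,g_j,\lambda_j)$, let $w_z=|\mathcal G|^{-j}\prod_{l\le j}\pi_{g_l,\lambda_l}$. For each $j$ we have $\sum_zw_z\equiv1$. Thus $\Pr[z]=\pE w_z$ is a probability distribution on transcripts of length $j$, and the reweighings $\pE_z$ of $\pE$ by $w_z$ average to $\pE$. Define
\[
\rho_z=\pE_z(xx^*)^{\otimes k},\qquad \Phi_j=\E_z\,S(\rho_z)\quad\text{($z$ of length $j$)}.
\]
Let $m=\lceil900\,k\log n\rceil$. Since $0\le\Phi_j\le k\log n$ for all $j\le m$, there is $j<m$ with $\Phi_j-\Phi_{j+1}\le1/900$. Fix this $j$.

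Draw $z$ of length $j$, and independently draw $g\in\mathcal G$ uniformly. Consider two ways of then drawing a pair $(\lambda,\lambda')$:
\[
P(\lambda,\lambda'\mid z,g)=\pE_z[\pi_{g,\lambda}\pi_{g,\lambda'}],\qquad Q(\lambda,\lambda'\mid z,g)=\pE_z[\pi_{g,\lambda}]\,\pE_z[\pi_{g,\lambda'}].
\]
For fixed $z$ and $g$, the second distribution is the product of the marginals of the first. Under $P$, the value $\lambda'$ is distributed as the outcome of measuring $X_g$ on the state $\rho_{(z,g,\lambda)}$, and these states average over $\lambda$ to $\rho_z$. Holevo's bound therefore gives
\begin{equation}\label{eq:close}
\KL(P\|Q)=\E_{z,g}\,I(\lambda:\lambda'\mid z,g)\le\Phi_j-\Phi_{j+1}\le\frac1{900}.
\end{equation}

\emph{Comparing $P$ and $Q$.} Pairwise independence of the signs gives
\[
\E_P[\lambda\lambda']=\E_g\,\pE\Big(\sum_ig_ip_i\Big)^2=\nu,\qquad \E_Q[\lambda\lambda']=\E_z\sum_i(\pE_zp_i)^2 .
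\]
By Cauchy--Schwarz for $\pE_z$, followed by \eqref{eq:fourth} and \eqref{eq:regular},
\[
\E_Q(\lambda\lambda')^2=\E_{z,g}\Big(\pE_z\norm{X_gx^{\otimes k}}^2\Big)^2\le\E_g\,\pE\norm{X_gx^{\otimes k}}^4=\E_P(\lambda\lambda')^2\le54\nu^2 .
\]
Now \eqref{eq:hellinger} and \eqref{eq:close} show that
\[
\nu-\E_z\sum_i(\pE_zp_i)^2\le\frac{2\sqrt{54}}{30}\,\nu<\frac\nu2 .
\]
So some transcript $z$ has $\sum_i(\pE_zp_i)^2\ge\nu/2\ge\mu/2$.

The two phases reweigh by a polynomial of total degree at most $4k\log(1/\mu)+2km\le D_0$. The remaining degree is at least $D_0$, which covers all the inequalities used above. There are at most $m(|\mathcal G|n^k)^m$ transcripts of length less than $m$, and we can try them all.
\end{proof}

\subsection{A parallel repetition theorem}

We now apply the pinning lemma to the vector $f_\eta(x,\cdot)^r$. Below, $C$ is a sufficiently large absolute constant.

\begin{lemma}[Halving]\label{lem:halving}
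Let $r\ge1$ and $D_r=Cr^4\eta^{-2}\log n$. Let $\pE_x$ and $\pE_y$ have degree $D\ge2D_r$. In time $n^{O(D)}$ one can find reweighings $\pE_x'$ and $\pE_y'$, by sums of squares of degree at most $D_r$, such that
\[
\pE_x'\pE_y'\,f_\eta^r\ge\Big(\tfrac12\,\pE_x\pE_y\,f_\eta^{2r}\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\mu=\pE_x\pE_yf_\eta^{2r}$, so that $\eta^{2r}\le\mu\le1$. Put $b=\lceil r/\eta\rceil\ge2$ and $k=rb$.

\emph{An estimator for $f_\eta^r$.} Let $V_y=(I\otimes y)^*M_\eta(I\otimes y)$. This is an $n\times n$ Hermitian matrix with entries quadratic in $y$, and $\ip{x,V_yx}=f_\eta$. Lagrange's identity, applied to each coordinate of $V_yx$, and the inequality $M_\eta^2\preceq M_\eta$ give
\[
\norm{V_yx}^2\sle\norm y^2\,\norm{M_\eta(x\otimes y)}^2\sle f_\eta\sle f_\eta^2/\eta .
\]
The last step multiplies $\eta\sle f_\eta$ by the sum of squares $f_\eta/\eta$.

On $(\C^n)^{\otimes b}$, let $\overline V_y=\frac1b\sum_{l=1}^bV_y^{(l)}$, where $V_y^{(l)}$ acts on the $l$-th factor. Then $\ip{x^{\otimes b},\overline V_yx^{\otimes b}}\equiv f_\eta$, and
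\[
\norm{\overline V_yx^{\otimes b}}^2\equiv\Big(1-\frac1b\Big)f_\eta^2+\frac1b\norm{V_yx}^2\sle\Big(1+\frac1r\Big)f_\eta^2 .
\]
Hence $Y_y=\overline V_y^{\otimes r}$, which acts on $(\C^n)^{\otimes k}$, satisfies
\begin{equation}\label{eq:estimator}
\ip{x^{\otimes k},Y_yx^{\otimes k}}\equiv f_\eta^r,\qquad \norm{Y_yx^{\otimes k}}^2\sle3f_\eta^{2r}.
\end{equation}
The certificates have degree at most $r(2b+4)\le4k$.

\emph{Coordinates.} Expand $Y_y=\sum_\alpha y^\alpha Y_\alpha$, where the $y^\alpha$ are the real monomials of degree $2r$ and the $Y_\alpha$ are Hermitian. Factor the positive semidefinite moment matrix as $\pE_y[y^\alpha y^\beta]=\sum_i\gamma_{i\alpha}\gamma_{i\beta}$ with real $\gamma_{i\alpha}$, and put $X_i=\sum_\alpha\gamma_{i\alpha}Y_\alpha$. There are at most $(2n)^{2r}$ of these matrices. For every real-bilinear map $\mathcal B$,
\begin{equation}\label{eq:bilinear}
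\sum_i\mathcal B(X_i,X_i)=\pE_y\,\mathcal B(Y_y,Y_y).
\end{equation}
Define $p_i,N,\widehat N$ from the $X_i$ as in Lemma~\ref{lem:pinning}. By \eqref{eq:bilinear}, \eqref{eq:estimator}, and Fact~\ref{fact:product},
\[
N\equiv\pE_yf_\eta^{2r}\sle1,\qquad \widehat N=\pE_y\norm{Y_yx^{\otimes k}}^2\sle3N,\qquad \pE_xN=\mu,
\]
with certificates of degree at most $4k$.

\emph{Reweighing $x$.} We have $\log(1/\mu)\le2r\log(1/\eta)\le2k$ and $k\le2r^2/\eta$. So the quantity $D_0$ in Lemma~\ref{lem:pinning} is at most $D_r$, and that lemma gives a reweighing $\pE_x'$ with $\sum_i(\pE_x'p_i)^2\ge\mu/2$. Let
\[
G(y)=\pE_x'\,f_\eta(x,y)^r .
\]
Applying \eqref{eq:bilinear} to $\mathcal B(X,X')=\pE_x'\ip{x^{\otimes k},Xx^{\otimes k}}\cdot\pE_x'\ip{x^{\otimes k},X'x^{\otimes k}}$, we obtain
\[
\pE_yG^2=\sum_i(\pE_x'p_i)^2\ge\mu/2 .
\]

\emph{Reweighing $y$.} By Fact~\ref{fact:product}, $G$ is a sum of squares of degree $2r$, and $\pE_yG\ge\eta^r>0$. Let $\pE_y'$ be the reweighing of $\pE_y$ by $G$. By Cauchy--Schwarz,
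\[
\pE_x'\pE_y'\,f_\eta^r=\frac{\pE_yG^2}{\pE_yG}\ge\big(\pE_yG^2\big)^{1/2}\ge\sqrt{\mu/2}.\qedhere
\]
\end{proof}

\begin{theorem}[Parallel repetition for independent pseudo-distributions]\label{thm:repetition}
Let $R\ge2$ be a power of two, and let $\pE_x,\pE_y$ have degree $D\ge CR^4\eta^{-2}\log n$. In time $n^{O(D)}$, Steps 2 and 3 of Algorithm~\ref{alg:round} find unit vectors $u,v$ with
\[
f_\eta(u,v)\ge\tfrac12\big(\pE_x\pE_y\,f_\eta^R\big)^{1/R}.
\]
In particular, $\pE_x\pE_y\,f^R\le\big(2(\BSS(M)+\eta)\big)^R$.
\end{theorem}

\begin{proof}
The steps $r=R/2,\dots,1$ together use degree at most $D_R/15$, and each needs at most $D_R/8$ to be available. So Lemma~\ref{lem:halving} applies at every step. Let $t_R=2\,\pE_x\pE_yf_\eta^R$ at the start, and let $t_r$ be the value of $2\,\pE_x\pE_yf_\eta^r$ after step $r$. The lemma says that $t_r\ge\sqrt{t_{2r}}$. Hence $t_1\ge t_R^{1/R}\ge(t_R/2)^{1/R}$.

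After the last step, put $\rho=\pE_x\,xx^*$ and $\sigma=\pE_y\,yy^*$. Then $t_1/2=\Tr(M_\eta(\rho\otimes\sigma))$ is a convex combination of the values $f_\eta(u,v)$ on the two eigenbases. This proves the first claim. The second follows from $0\sle f\sle f_\eta$ and $f_\eta(u,v)\le\BSS(M)+\eta$.
\end{proof}

\subsection{Proof of the main theorem}

We combine the pieces in a form that Section~\ref{sec:qn} will also use.

\begin{proposition}\label{prop:round}
Let $0<L\le\log\frac1{4\eta^c}$. Let $r_0$ be a power of two, let $J\ge1$ be an integer, and put $R_{\max}=2^Jr_0$. Suppose that $\pE$ has degree $D\ge CR_{\max}^4\eta^{-2}\log n$ and satisfies
\[
\pE f\ge c,\qquad S_{r_0}/r_0\le JL .
\]
Then Algorithm~\ref{alg:round} runs in time $n^{O(D)}$ and outputs $u,v$ with $f(u,v)>\eta$.
\end{proposition}

\begin{proof}
Sum \eqref{eq:telescope} over the $J$ values $R=2r_0,4r_0,\dots,2^Jr_0$. The sum is at most $S_{r_0}/r_0\le JL$, so one of these values has $\Delta_R\le RL$. For this $R$, Lemma~\ref{lem:decouple} gives $\pE_x\pE_yf_\eta^R\ge(4\eta)^R$. Theorem~\ref{thm:repetition} then produces a pair with $f_\eta(u,v)\ge2\eta$. Since $f_\eta(u,v)=\eta+(1-\eta)f(u,v)$, we conclude that $f(u,v)\ge\eta/(1-\eta)>\eta$.
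\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cs}]
Apply Proposition~\ref{prop:round} with $\eta=s$, $r_0=1$, and $J=\lceil(2\log n)/L\rceil$. The entropy hypothesis holds because $S_1\le2\log n$. We have $R_{\max}\le2n^{2/L}$, so degree $O(s^{-2}n^{8/L}\log n)$ suffices.
\end{proof}

\section{\texorpdfstring{Best Separable State: $1$ vs $q/n$}{Best Separable State: 1 vs q/n}}\label{sec:qn}

When the soundness is $q/n$, we can replace the dimension $n$ in the exponent by $q$.

\begin{theorem}\label{thm:qn}
Let $1\le q\le n/16$ and $1\le L\le\log(n/q)-3$. There is
\[
D=O\big(4^L\,(8q)^{8/L}\log^5n\big)
\]
such that, from any degree-$D$ pseudo-expectation with $\pE f\ge1-1/\log n$, one can find unit vectors $u,v$ with $f(u,v)>q/n$ in time $n^{O(D)}$.
\end{theorem}

The second part of Theorem~\ref{thm:main} follows by taking $L=\min\{\log(n/q)-3,\sqrt{\log8q}\}$, since $\log(n/q)-3\ge\frac14\log(n/q)$. When $q\le2^{-20}n$ one may also take $L=17$, which gives degree $O(q^{8/17}\log^5n)$.

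The algorithm adds one step before Algorithm~\ref{alg:round}. It computes eigenbases of $\rho=\pE xx^*$ and $\sigma=\pE yy^*$. It then evaluates $f(e_i,v)$ and $f(u,e_i)$ for all standard basis vectors $e_i$ and all $u,v$ in the respective eigenbases.

\subsection{A low-soundness entropy bound}

\begin{lemma}\label{lem:entropy}
Let $r\ge\log n$, and let $\pE$ have degree at least $4r$ and satisfy $\pE f\ge1-1/\log n$. If the additional step finds no value above $q/n$, then $S_r/r\le2\log(8q)$.
\end{lemma}

\begin{proof}
Put $s=q/n$ and $\tau=(I/n)\otimes\sigma$. By assumption, $\Tr(M\tau)\le s$. In the state $\omega_1$ we have $\KL(\omega_1\|\tau)=\log n-S(A|B)$.

Measure $\{M,I-M\}$, and let $Z\in\{0,1\}$ indicate rejection. On $\tau$ we have $\E s^Z\le2s$, and on $\omega_1$ we have $\E Z\le1/\log n$. Since $\log(1/s)\le\log n$, Fact~\ref{fact:quantum} and \eqref{eq:dv} give
\[
\log(2s)\ge S(A|B)-\log n-1 .
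\]
That is, $S(A|B)\le\log(4q)$. By symmetry, $S(B|A)\le\log(4q)$.

In $\omega_{l+1}$, any one $A$ register together with any one $B$ register is in the state $\omega_1$. For $1\le l<r$, the chain rule and strong subadditivity give
\[
S_{l+1}-S_l\le S(A_{l+1}|B_1)+S(B_{l+1}|A_1)\le2\log(4q).
\]
Therefore $S_r\le2\log n+2r\log(4q)\le2r\log(8q)$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:qn}]
If the additional step finds a value above $q/n$, we are done. Otherwise, put $c=1-1/\log n$ and $\eta=2^{-L-3}$. Then $\eta\ge q/n\ge1/n$. This implies $\eta^c\le2\eta$, and hence $L\le\log\frac1{4\eta^c}$.

Let $r_0$ be the least power of two that is at least $\log n$, and let $J=\lceil2\log(8q)/L\rceil$. Lemma~\ref{lem:entropy} gives $S_{r_0}/r_0\le JL$. Moreover, $R_{\max}=2^Jr_0\le4(8q)^{2/L}\log n$. So Proposition~\ref{prop:round} applies at the stated degree, and it yields $f(u,v)>\eta\ge q/n$.
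\end{proof}

\section{The limit of independent rounding}\label{sec:limit}

Our analysis reweighs the two marginals and then bounds the average value $\pE_x'\pE_y'f$ from below. We show that any analysis of this form needs degree $n^{\Omega(1/\log(1/s))}$ to exceed the value $s$, even when it starts from an actual distribution over perfect solutions. This is a limitation of the rounding, and not an integrality gap for the relaxation.

Let $n=d^t$ with $d\ge2$, and identify $\C^n$ with $(\C^d)^{\otimes t}$. Let $M$ be the tensor product, over $1\le l\le t$, of the projectors onto the symmetric subspace of the $l$-th factors of $x$ and $y$. Let $\mathcal D$ be the distribution of $a_1\otimes\dots\otimes a_t$, where the $a_l$ are independent uniformly random unit vectors. Taking $x=y\sim\mathcal D$ gives $f(x,y)=1$ with probability one.

\begin{proposition}\label{prop:limit}
There is an absolute constant $C'$ such that the following holds whenever $d\ge C'(D+1)$. If $\E_x'$ and $\E_y'$ are reweighings of $\mathcal D$ by sums of squares of degree at most $D$, then $\E_x'\E_y'f\le(3/4)^t$.
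\end{proposition}

\begin{proof}
For $x=\bigotimes_la_l$ and $y=\bigotimes_lb_l$, we have $f(x,y)=\prod_l\frac12(1+|\ip{a_l,b_l}|^2)$. We claim that for every unit vector $b$, and every polynomial $w$ of degree at most $D$ that is nonnegative on the unit sphere of $\C^d$,
\begin{equation}\label{eq:cap}
\E_a\big[w(a)\,|\ip{a,b}|^2\big]\le\tfrac12\,\E_a\,w(a).
\end{equation}
Given this, fix $y$ and apply \eqref{eq:cap} to $a_1,\dots,a_t$ in turn, holding the other vectors fixed. Each application replaces one factor of $f$ by $3/4$, which proves the proposition.

To prove \eqref{eq:cap}, average $w$ over the unitaries that preserve the line through $b$. This turns $w$ into $h(\theta)$, where $\theta=|\ip{a,b}|^2$ and $h$ is a polynomial of degree at most $D$ that is nonnegative on $[0,1]$. The density of $\theta$ is proportional to $(1-\theta)^{d-2}$.

Put $H=\int_0^{1/8}h$, and expand $h$ in the Legendre polynomials of the interval $[0,1/8]$. The $l$-th coefficient is at most $8(2l+1)H$ in absolute value, and the $l$-th polynomial is bounded by $30^l$ on $[0,1]$. So $h\le K^{D+1}H$ on $[0,1]$ for an absolute constant $K$. If $C'$ is large enough, then
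\[
\int_{1/2}^1\big(\theta-\tfrac12\big)h(\theta)(1-\theta)^{d-2}\,d\theta\le\frac{K^{D+1}H}{2^{d-2}}\le\frac38\Big(\frac78\Big)^{d-2}H\le\int_0^{1/2}\big(\tfrac12-\theta\big)h(\theta)(1-\theta)^{d-2}\,d\theta .
\]
This is \eqref{eq:cap}.
\end{proof}

With $s=(3/4)^t$, the required degree is $\Omega(n^{1/t})$, which matches the form of the exponent in Theorem~\ref{thm:cs}. With $t=2$, independent rounding needs degree $\Omega(\sqrt n)$ to exceed $9/16$. The case $t=3$ gives only $\Omega(n^{1/3})$ for the value $27/64$, so the bound for $1$ versus $1/2$ needs one more observation. The same proof works with any constant $\kappa>0$ in place of $\frac12$ in \eqref{eq:cap}, after shrinking the interval $[0,1/8]$ and enlarging $C'$. It then gives $\E_x'\E_y'f\le((1+\kappa)/2)^t$. Taking $t=2$ and $\kappa=1/3$ shows that degree $\Omega(\sqrt n)$ is needed to exceed $4/9$, and so also to exceed $1/2$. Going below the square root for such gaps will require a different rounding.

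\end{document}
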